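\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*),ref=(\roman*)}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\h}{\widehat h}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Lehmer's problem for rational maps]{Lehmer's problem for rational maps over finitely generated fields}
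\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finitely generated extension of $\Q$, equipped with Moriwaki's arithmetic height. Let $f\in K(z)$ be a rational map of degree at least $2$ which is neither a Latt\`es map nor conjugate to a map over $\ovl\Q$. We prove that every wandering point of degree $D$ over $K$ has canonical height at least $c(\eps)D^{-1-\eps}$. This establishes the dynamical Lehmer conjecture up to $\eps$ for these maps, and the exponent $1$ is optimal. We also prove an asymptotically sharp lower bound for the ramification of the field generated by a wandering point of small height.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1933, Lehmer \cite{Leh33} asked whether an algebraic number of degree $D$ which is neither zero nor a root of unity has Weil height at least $c/D$. Dobrowolski \cite{Dob79} proved this up to a power of $\log D$, and Laurent \cite{Lau83} did the same for elliptic curves with complex multiplication. Both problems are cases of the dynamical Lehmer conjecture \cite[Conjecture 3.25]{Sil07}. For a rational map $f$ of degree $d\ge2$ over a number field $K$, with canonical height $\h$, it predicts a constant $c>0$ such that
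\begin{equation}\label{eq:Lehmer}
\h(a)\ge \frac{c}{[K(a):K]}
\end{equation}
whenever $a\in\PP(\ovl K)$ is wandering, that is, has infinite forward orbit.

Much less is known for maps which do not come from algebraic groups. For arbitrary $f$, a counting theorem of Baker \cite{Bak06} gives the lower bound $\exp(-CD\log 2D)$. Habegger and Schmidt \cite{HS24,HS26} obtained $c/D^2$ for certain postcritically finite polynomials. Very recently, Mello \cite{Mel26} reached $D^{-1-o(1)}$ for monic integral polynomials of degree $p^r$ that are congruent to $z^{p^r}+c$ modulo the prime $p$.

The inequality \eqref{eq:Lehmer} makes sense for every $f\in\C(z)$. The coefficients of $f$ lie in a finitely generated field $K$, and Moriwaki \cite{Mor00} constructed heights on such fields which have the Northcott property. (The classical Lehmer problem for these heights is discussed in \cite{Haj24}.) Concretely, fix a transcendence basis $\mathbf t=(t_1,\dots,t_\ell)$ of $K/\Q$, and let $\lambda$ be the product of the Fubini--Study probability measures on $\C^\ell$. If $\alpha\in\ovl K$ is a root of the irreducible polynomial $P_\alpha\in\Z[\mathbf t,z]$, put
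\begin{equation}\label{eq:height}
h(\alpha)=\frac1{\deg_zP_\alpha}\int_{\C^\ell}\int_0^1\log|P_\alpha(\tau,\ee^{2\pi i\theta})|\,d\theta\,d\lambda(\tau).
\end{equation}
Set $h(\infty)=0$ and $\h=\lim d^{-n}h\circ f^n$. For $\ell=0$ these are the usual Weil and canonical heights. Our main theorem gives the exponent in \eqref{eq:Lehmer}, up to $\eps$, for maps with transcendental moduli.

\begin{theorem}\label{thm:Lehmer}
Let $K$ be a finitely generated extension of $\Q$ and let $f\in K(z)$ have degree $d\ge2$. Assume that $f$ is not a Latt\`es map and is not conjugate over $\ovl K$ to an element of $\ovl\Q(z)$. For every $\eps>0$ there is a $c>0$ such that every wandering $a\in\PP(\ovl K)$ satisfies
\[
\h(a)\ge\frac{c}{[K(a):K]^{1+\eps}}.
\]
The same holds with $[K(a):K]$ replaced by $[\ovl\Q K(a):\ovl\Q K]$.
\end{theorem}

Apart from the Latt\`es maps, the hypotheses exclude only countably many conjugacy classes of complex rational maps. No congruence condition is imposed, and the critical orbits may be independent or related in any way. We know of no published bound that is polynomial in the degree in this generality. The exponent $1$ cannot be lowered: if $b\in\PP(K)$ is wandering and $f^n(a)=b$, then $[K(a):K]\le d^n$ and $\h(a)=d^{-n}\h(b)$. The theorem does fall short of \eqref{eq:Lehmer} by the $\eps$, it says nothing about maps over number fields, and our constant $c$ is not effective.

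Theorem \ref{thm:Lehmer} comes from two opposite estimates for ramification. Let $K_0$ be the algebraic closure of $\Q(t_2,\dots,t_\ell)$ in $K$, so that $K=K_0(B)$ for a smooth projective geometrically integral curve $B/K_0$. After renumbering the $t_i$ and passing to a finite extension of $K$, we may assume that
\begin{equation}\label{eq:standing}
\begin{gathered}
f\text{ is not isotrivial over }B,\quad f\text{ is not Latt\`es},\\
\text{and the critical points of }f\text{ are }K\text{-rational.}
\end{gathered}
\end{equation}
Let $h_B$ and $\h_B$ be the geometric Weil and canonical heights of the function field $K_0(B)$. The critical height
\[
H=\sum_c(e_c-1)\,\h_B(c),
\]
where $e_c$ is the local degree of $f$ at $c$, is then positive. A point $a\in\PP(\ovl K)$ defines a branched cover of $B$ over $\ovl{K_0}$. We call the degree of this cover the \emph{geometric degree} of $a$, and we write $\ram(a)$ for the degree of its ramification divisor divided by the geometric degree.

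\begin{theorem}\label{thm:lower}
Assume \eqref{eq:standing} and let $0<\eps<H$. There is a $C$ such that every wandering $a\in\PP(\ovl K)$ satisfies
\[
\ram(a)\ge(H-\eps)\log_d\frac1{\h(a)}-C.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Assume \eqref{eq:standing} and let $\eps>0$. There is a $C$ such that every $a\in\PP(\ovl K)$ of geometric degree $D$ satisfies
\[
\ram(a)\le(H+\eps)\log_dD+2D\,\h_B(a)+C.
\]
\end{theorem}

For the points $a\in f^{-n}(b)$ above, the two theorems give $\ram(a)\sim Hn$, so the constant $H$ is sharp in both. Theorem \ref{thm:upper} is a dynamical form of Mahler's discriminant inequality \cite{Mah64}. With an unspecified constant in place of $H$, it follows from \cite{Bak06}. The earlier work closest to Theorem \ref{thm:lower} is that of Ji and Xie \cite{JX26}. They discovered that bifurcations force the genus of a generic sequence of small curves to grow faster than the degree, and proved this in every dimension. Theorem \ref{thm:lower} determines the rate for wandering points on $\PP$. To deduce Theorem \ref{thm:Lehmer} it is essential that the constants in the two theorems agree.

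\subsection{Proof Strategy}
Consider first $f(z)=z^2+t$, where $H=1/2$. A point $a$ of degree $D$ is a function on a $D$-sheeted cover $Z$ of the $t$-line, and so are its iterates $a_k=f^k(a)$. Suppose that $\h(a)=2^{-n}$. For $k$ well below $n$, the branches of $a_k$ move almost stably with $t$. The critical value $z=t$ does not, and one expects about $D$ transverse crossings between it and the branches of $a_k$. But $a_k-t=a_{k-1}^2$ has no simple zeros on $Z$. The crossing sheets must therefore be joined by branch points, and each $k$ accounts for $D/2$ of these. If different $k$ use different branch points, then $Z$ has about $nD/2$ branch points or more. The discriminant of $a$ leaves room for only about $(D/2)\log_2D$, so $n\le(1+o(1))\log_2D$.

We do not count crossings directly. As in the theory of laminar currents \cite{BLS93}, we cut $B$ into small squares $Q$. For most squares we find a small region in $\PP$ with the following property: a sheet on which $a_k$ visits this region lies in a component of $Z|_Q$ of degree at least $2$. Equidistribution then counts these sheets.

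\subsection{Counting Each Branch Point Once}
The main difficulty is that one branch point might serve several values of $k$, possibly through different critical orbits. This does happen when $a$ is periodic. To rule it out for wandering $a$, we show that visits of $a_i$ and $a_k$ to our regions rarely occur on the same sheet.

For distant $i$ and $k$ we use determinants in the dynamical bases of Baker \cite{Bak06} and Looper \cite{Loo24}. We change the basis so that most of its members are small where the points concentrate, as Looper and Yap do at non-archimedean places in \cite[Section 8]{LY26}. This requires that $(a_i,a_k)$ lie on no curve of low degree. In Section \ref{sec:relations} we prove this for all but very few pairs, by following a wandering critical point along the orbit of such a curve. Ramification plays a related role in Pakovich's study of invariant curves \cite{Pak23}.

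\subsection{Transversality}
The regions come from a similarity between parameter space and dynamical space at typical points of the bifurcation measure. Statements of this kind appear in \cite{Duj13,AGMV19,JX23}. We need one at a single scale that is common to all critical orbits, and we prove it in Section \ref{sec:squares} by counting inverse branches in the manner of Briend and Duval \cite{BD01}.

Sections \ref{sec:upper} to \ref{sec:squares} are independent of one another. They are combined in Sections \ref{sec:lower} and \ref{sec:final}.

\section{Background}
This section fixes notation for heights, Green's functions and Green currents. The letter $C$ denotes constants which may depend on $f$, $K$ and data already fixed, but never on the point $a$. For any point $a$ we write $a_k=f^k(a)$.

\subsection{Heights over Finitely Generated Fields}
The places of $\Q(\mathbf t)$ are of two kinds. An irreducible $P\in\Z[\mathbf t]$, taken up to sign, gives the absolute value $\ee^{-\ord_P}$, and we assign it the mass $\int\log|P|\,d\lambda$. The archimedean places are the embeddings $\Q(\mathbf t)\to\C$, which form a subset of $\C^\ell$ of full measure, and we give them the measure $\lambda$. In one variable,
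\begin{equation}\label{eq:FS}
\int\log|\tau-\beta|\,d\lambda(\tau)=\tfrac12\log(1+|\beta|^2)\ge\max\{\log^+|\beta|,\ \tfrac12\log|2\beta|\}.
\end{equation}
Hence $\int\log|P|\,d\lambda$ is at least the logarithmic Mahler measure of $P$, and all masses are non-negative. For a finite extension $L$, divide the mass of each place among its extensions according to local degrees. This gives a measure space $M_L$ satisfying the product formula $\int\log|x|_w\,dw=0$ for $x\in L^\times$. By Gauss's lemma and Jensen's formula, $h(\alpha)=\int\log^+|\alpha|_w\,dw$.

Factor $P_\alpha$ as a polynomial in $t_i$, and use the last bound in \eqref{eq:FS}. The leading and constant coefficients are nonzero integer polynomials, so they contribute non-negatively, and we get
\[
h(\alpha)\ge\frac{\log2}{2}\cdot\frac{\deg_{t_i}P_\alpha}{\deg_zP_\alpha}.
\]
Together with the comparison to the Mahler measure, this gives the Northcott property: only finitely many points have bounded degree and height. Taking $i=1$, it also gives $h_B\le Ch$, and thus
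\begin{equation}\label{eq:compare}
\h_B\le C\,\h.
\end{equation}

Under the hypotheses of Theorem \ref{thm:Lehmer}, some coordinate of the moduli point of $f$ is transcendental. It remains transcendental over $\Q(t_j:j\ne i)$ for some $i$, and we take $i=1$. Enlarging $K$ by a finite extension leaves $\h$ unchanged and does not increase degrees. So we assume \eqref{eq:standing} from now on.

We use two theorems about non-isotrivial maps. By Baker \cite{Bak09}, $\h_B(a)=0$ only if $a$ is preperiodic. By McMullen \cite{McM87}, if all critical points are preperiodic then $f$ is a Latt\`es map. Hence $f$ has a wandering critical point and $H>0$.

\subsection{Green's Functions}
Fix a homogeneous lift $F$ of $f$ over $K$. For an absolute value $w$, let $\|\cdot\|$ be the maximum norm and let $G_w=\lim d^{-j}\log\|F^j\|$. Put $c_w=\sup|G_w-\log\|\cdot\||$. This vanishes when $w$ is non-archimedean and $F$ has integral coefficients and unit resultant. The usual resultant identities show that $c_w$ is integrable on $M_K$. Writing $\tilde x$ for a lift of $x\in\PP$, we define
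\[
g_w(x,y)=-\log|\tilde x\wedge\tilde y|+G_w(\tilde x)+G_w(\tilde y),\qquad
\|P\|_w(x)=|P(\tilde x)|\,\ee^{-(\deg P)G_w(\tilde x)}
\]
for a binary form $P$. Note that $g_w\ge-2c_w$.

\subsection{Green Currents}\label{sec:currents}
Fix an embedding $\iota:K_0\to\C$ and regard $B$ as a compact Riemann surface. Let $B^\circ\subset B$ be a cofinite set on which $F$ is holomorphic with nonzero resultant, and on which $t_1$ is a local coordinate. We obtain maps $f_t$ for $t\in B^\circ$. Let $\omega$ be the Fubini--Study form of mass one. The Green current $T$ on $B^\circ\times\PP$ is closed and positive, and $T-\omega$ has a continuous potential that is H\"older in the fiber variable, locally uniformly in $t$. Its slices are the measures of maximal entropy $\mu_t$. They have no atoms, vary continuously with $t$, and satisfy $f_t^*\mu_t=d\cdot\mu_t$.

If $[K(a):K]=D$, then $K(a)\otimes_\iota\C$ defines a compact Riemann surface $Z$, possibly disconnected, of degree $D$ over $B$. Its components are conjugate, so the ramification divisor of $Z\to B$ has degree $D\ram(a)$. Over $B^\circ$ we have $a_k^*T=d^ka^*T$. The geometric height is the mass of this measure \cite[Theorem B]{GV19}:
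\begin{equation}\label{eq:mass}
\int a^*T=D\,\h_B(a).
\end{equation}

Call $t\in B$ \emph{generic} if $t_1(t)$ is transcendental over $\iota(K_0)$. The archimedean places of $K$ are the pairs $(\iota,t)$ with $t$ generic, and the conditional measure on $B$ is proportional to $t_1^*\omega$. For generic $t$, the values of $a$ on the fiber $Z_t$ are its conjugates at that place.

Finally, $\D(y,r)$ denotes the image of $\{|z|<r\}$ under a rotation of the sphere taking $0$ to $y$. Derivatives $\|u'\|$ of maps $B^\circ\to\PP$ are spherical derivatives with respect to $t_1$.

\section{An Upper Bound for Ramification}\label{sec:upper}
Here we prove Theorem \ref{thm:upper}. We work over $\C(B)$, with one fixed extension to the algebraic closure of each place $w\in B$. Let $S$ be the finite set of places at which $F$ fails to have integral coefficients and unit resultant. For a finite set $\Sigma$, put $E_w(\Sigma)=\sum_{x\ne y\in\Sigma}g_w(x,y)$. If $\Sigma$ is Galois stable, the product formula gives
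\begin{equation}\label{eq:energy}
\sum_wE_w(\Sigma)=2(|\Sigma|-1)\sum_{x\in\Sigma}\h_B(x).
\end{equation}
We find the sharp constant in Baker's lower bound for $E_w$ by comparing $\Sigma$ with a set of iterated preimages.

\begin{proposition}\label{prop:Elkies}
For each $q\ge1$ there is a $C_q>0$ such that every set $\Sigma$ of $M=qd^s$ points satisfies $\sum_{w\in S}E_w(\Sigma)\ge-M(sH+C_q)$.
\end{proposition}

\begin{proof}
We use potential theory on the Berkovich line \cite{BR10}. Choose distinct constants $y_1,\dots,y_q\in\C$ such that, for each $w\in S$, the residue disc of $y_i$ contains no postcritical point and has measure zero for the canonical measure $\mu_w$. This excludes only countably many constants. Let $\Sigma_0=f^{-s}\{y_1,\dots,y_q\}=\{z_1,\dots,z_M\}$.

Fix $w\in S$. In residue characteristic zero, finite \'etale covers of a disc are trivial. So the preimage of our residue discs under $f^s$ is a disjoint union of open discs $U_j\ni z_j$ of measure zero, and $f^s$ sends the boundary point $\zeta_j$ of $U_j$ to the Gauss point. Put
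\[
\phi_j(x)=\sum_{j'\ne j}g_w(x,z_{j'})=\sum_{i=1}^qg_w(f^s(x),y_i)-g_w(x,z_j)+\text{const}.
\]
This function is harmonic on $U_j$, hence equal to $\phi_j(\zeta_j)$ there. Outside $U_j$ we have $g_w(x,z_j)\le g_w(\zeta_j,z_j)$, because $g_w(\cdot,z_j)$ is non-increasing along paths leading away from $z_j$. The sum over $i$ is at least $-2qc_w$ everywhere and at most $2qc_w$ at $\zeta_j$. Therefore $\phi_j(x)\ge\phi_j(z_j)-4qc_w$ for all $x$.

The quotient of the Vandermonde determinants of $\Sigma$ and $\Sigma_0$ is the determinant of the Lagrange forms of $\Sigma_0$ evaluated on $\Sigma$. The ultrametric inequality now gives
\begin{equation}\label{eq:Lagrange}
\tfrac12E_w(\Sigma_0)-\tfrac12E_w(\Sigma)\le\sum_j\sup_x\big(\phi_j(z_j)-\phi_j(x)\big)\le4qc_wM.
\end{equation}

By \eqref{eq:energy}, $\sum_{w\in S}E_w(\Sigma_0)\ge-\sum_{w\notin S}E_w(\Sigma_0)$. For $w\notin S$, the function $g_w$ is minus the logarithm of the chordal distance, and points over different $y_i$ contribute zero. For $z\in f^{-s}(y_i)$, good reduction gives
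\[
\sum_{z'\in f^{-s}(y_i),\,z'\ne z}g_w(z,z')=\sum_{j<s}\sum_c(e_c-1)\,g_w(f^j(z),c),
\]
as both sides are minus the logarithm of the spherical derivative of $f^s$ at $z$. It also gives $\sum_{z\in f^{-s}(y_i)}g_w(f^j(z),c)=d^jg_w(f^{s-j}(c),y_i)$. Consequently
\[
\sum_{w\notin S}E_w(\Sigma_0)\le q\sum_{j<s}d^j\sum_c(e_c-1)\,h_B(f^{s-j}(c))\le M(sH+C).
\]
Combining this with \eqref{eq:Lagrange} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\Sigma$ be the set of conjugates of $a$ over $\C(B)$. A point of ramification index $e$ above $w\notin S$ gives $e$ conjugates with $g_w\ge1/e$ pairwise, and so contributes at least $e-1$ to $E_w(\Sigma)$. By \eqref{eq:energy},
\[
D\ram(a)\le D|S|+2D^2\,\h_B(a)-\sum_{w\in S}E_w(\Sigma).
\]
Fix a large integer $q_0$. We may assume $D\ge q_0$. Choose $s$ with $q_0d^s\le D<q_0d^{s+1}$, and put $q=\lfloor D/d^s\rfloor$ and $M=qd^s$. Averaging Proposition \ref{prop:Elkies} over the $M$-element subsets of $\Sigma$ yields
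\[
-\sum_{w\in S}E_w(\Sigma)\le D\,\frac{D-1}{M-1}(sH+C_q)\le D\Big(1+\frac1{q_0-1}\Big)(H\log_dD+C_q).
\]
Since $q<dq_0$, the theorem follows.
\end{proof}

\section{Determinants and Equidistribution}\label{sec:det}
In this section we control the conjugates of a small point of $\PP$ or $\PP\times\PP$ at most archimedean places.

Let $M=d^s$ with $s\ge1$. Let $\mathcal B$ be the set of products $\prod_{j<s}P_j(F^j)$, where each $P_j$ is a monomial of degree $d-1$. Since $1,z,\dots,z^{d-1}$ are linearly independent over $K(f(z))$, induction on $s$ shows that $\mathcal B$ is a basis of the binary forms of degree $M-1$. Every $P\in\mathcal B$ satisfies
\begin{equation}\label{eq:basis}
\log\|P\|_w\le(d-1)s\,c_w.
\end{equation}

Let $r\in\{1,2\}$. We say that $\alpha=(\alpha_i)\in\PP(\ovl K)^r$ is \emph{$M$-generic} if no nonzero form over $K$ of degree $M-1$ in each variable vanishes at $\alpha$. We can then choose $M^r$ conjugates of $\alpha$ at which the determinant $\Theta$ of the basis $\mathcal B^{\otimes r}$ is nonzero. At a place $w'$ of the Galois closure of $K(\alpha)$, let $\|\Theta\|_{w'}$ be its absolute value, multiplied by $\ee^{-(M-1)G_{w'}}$ for each coordinate of each chosen point. For an archimedean place $w$ of $K$, define
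\[
\Lambda_w(\alpha,M)=\frac1{M^{r+1}}\cdot\Big(\text{mean over }w'\mid w\text{ of }\log^+\frac1{\|\Theta\|_{w'}}\Big)+\frac{\log M}M.
\]

\begin{proposition}\label{prop:defect}
The integral of $\Lambda_w(\alpha,M)$ over the archimedean places is at most $\sum_i\h(\alpha_i)+C(\log M)/M$.
\end{proposition}

\begin{proof}
The product formula gives $\int\log\|\Theta\|=-(M-1)M^r\sum_i\h(\alpha_i)$. By \eqref{eq:basis}, we have $\int\log^+\|\Theta\|\le CM^r\log M$. Subtract the first from the second.
\end{proof}

Now fix $\iota$ and a compact set $\Omega'\subset B^\circ$, and let $t\in\Omega'$ be generic. Let $\sigma_t$ be the uniform probability measure on the conjugates of $\alpha$ at $t$. It is the mean over $w'$ of the uniform measures on the $M^r$ chosen points. So in the next two proofs it is enough to treat one $w'$ and then average.

\begin{proposition}\label{prop:one}
If $r=1$, every Lipschitz function $\psi$ on $\PP(\C)$ satisfies
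\[
\Big|\int\psi\,d\sigma_t-\int\psi\,d\mu_t\Big|\le C\Lip(\psi)\,\Lambda_t(\alpha,M)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_M$ be the chosen points. Let $g^\circ$ be $g_t$ normalized to have mean zero for $\mu_t$, and put $E=\sum_{i\ne j}g^\circ(x_i,x_j)$. As $\Theta$ is a constant multiple of the Vandermonde determinant, $\log\|\Theta\|+E/2$ does not depend on the $x_i$. Integrating it against $\mu_t^M$ and using \eqref{eq:basis} shows that it is at most $CM\log M$.

We finish with the regularization argument of \cite{FRL06}. Let $\sigma'$ be the mean of the uniform measures on circles of radius $M^{-1/\xi}$ about the $x_i$, where $\xi\le1$ is a H\"older exponent for the potentials of the $\mu_t$. Then $\iint g^\circ\,d\sigma'd\sigma'\le M^{-2}E+C(\log M)/M$. The left side is a constant times the Dirichlet energy of the potential of $\sigma'-\mu_t$. The Cauchy--Schwarz inequality and the concavity of the square root give the result.
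\end{proof}

\begin{proposition}\label{prop:two}
Let $r=2$ and $\rho\le1$. For $i=1,2$, let $\gamma_i$ be a holomorphic inverse branch of $f_t^{m_i}$ on a disc $\D(y_i,\rho)$, where $d^{m_i}\le M$. Put $Y_i=\gamma_i(\D(y_i,\rho/2))$. Then
\[
\sigma_t(Y_1\times Y_2)\le Cd^{-m_1-m_2}+Cd^{m_1+m_2}\Lambda_t(\alpha,M).
\]
\end{proposition}

\begin{proof}
Choose a holomorphic lift $\tilde y$ of the inclusion $\D(y_i,\rho)\subset\PP$ with $1/2\le\|\tilde y\|\le2$. Choose a holomorphic lift $\tilde\gamma_i$ of $\gamma_i$ with $F^{m_i}(\tilde\gamma_i)=\tilde y$. Then $|G_t(\tilde\gamma_i)|\le Cd^{-m_i}$. If a form $P$ of degree $M-1$ vanishes to order $q_i$ at $\gamma_i(y_i)$, the Schwarz lemma for $P\circ\tilde\gamma_i$ gives
\[
\sup_{Y_i}\|P\|\le2^{-q_i}\exp(CMd^{-m_i})\sup\|P\|.
\]
Take $q_i\le C'Md^{-m_i}$ large enough that the factor on the right is at most $\exp(-Md^{-m_i})$.

In the $i$th variable, apply a unitary matrix to $\mathcal B$ so that all but at most $q_i$ of its members vanish to order $q_i$ at $\gamma_i(y_i)$. This preserves $\|\Theta\|$, and the new members have norm at most $M^C$. All but at most $q_1q_2$ members of the product basis are now at most $M^{2C}\exp(-Md^{-m_1-m_2})$ on $Y_1\times Y_2$. If $X$ of the chosen points lie in $Y_1\times Y_2$, each term of the determinant has at least $X-q_1q_2$ such factors. Hence
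\[
\log\|\Theta\|\le CM^2\log M-(X-q_1q_2)Md^{-m_1-m_2},
\]
which is the required bound for $X/M^2$.
\end{proof}

\section{Algebraic Relations between Iterates}\label{sec:relations}
We next show that distant iterates of a small wandering point almost always form a generic pair. Only the geometric height is involved.

Let $N\ge2$. An irreducible curve $V\subset\PP\times\PP$ over $\ovl K$ will be called \emph{$N$-bounded} if both coordinates $x,y$ are nonconstant on $V$, and its equation has partial degrees and height $h_B$ at most $N$. Gauss's lemma, resultants and the Riemann--Hurwitz formula give the following facts.
\begin{enumerate}
\item Every $(x,y)\in V$ satisfies $h_B(y)\le N(h_B(x)+1)$.
\item We have $h_B(x)\le2N^2$ at any common point of two distinct $N$-bounded curves, and at any ramification point of $x$ on the normalization $\widetilde V$.
\item The function $y$ has at most $2N^2$ ramification points on $\widetilde V$.
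\end{enumerate}

\begin{lemma}\label{lem:periodic}
Let $V$ be $N$-bounded and put $V_s=(f\times f)^s(V)$. Among the curves $V_s$ there are at most $C\log N$ distinct $N$-bounded ones.
\end{lemma}

\begin{proof}
Fix a wandering critical point $c$. An orbit leading to $c$ passes through each critical point at most once, so $f^{-j}(c)$ has at least $d^j/C$ elements. We can thus choose $1\le J\le C\log N$ such that $h_B(f^J(c))>2N^2$ and $|f^{-j}(c)|>2N^2$ for all $j\ge J$.

Suppose that $s\ge2J$ and $V_s$ is $N$-bounded. The induced map $\pi:\widetilde V\to\widetilde V_s$ satisfies
\[
x\circ\pi=f^s\circ x,\qquad y\circ\pi=f^s\circ y.
\]
By (iii) there is a point $p\in\widetilde V$ with $f^{s-J}(x(p))=c$ at which $y$ is unramified. The function $f^s\circ x$ is ramified at $p$. On the other hand $x(\pi(p))=f^J(c)$, so $x$ is unramified at $\pi(p)$ by (ii). Therefore $\pi$ is ramified at $p$. The second identity now shows that $f^s$ is ramified at $y(p)$.

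It follows that $V_s$ contains a point $(f^J(c),y)$ with $y$ postcritical. By (i), $h_B(y)\le N^C$. Since wandering critical points have positive height, only $O(\log N)$ postcritical points satisfy this bound. By (ii), each of the resulting points $(f^J(c),y)$ lies on at most one $N$-bounded curve.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $\theta>0$, let $n$ be large, and put $M=d^{\lfloor n^{1/3}\rfloor}$. Let $a$ be wandering, with $\h(a_n)\le1$ and $[K(a_n):K]\ge d^{\theta n}$. There is a $C$, independent of $n$ and $a$, such that $(a_i,a_k)$ is $M$-generic for all but $Cn^{2/3}$ of the pairs $0\le i<k\le n$ with $k-i>Cn^{1/3}$.
\end{proposition}

\begin{proof}
Call $(i,k)$ special if $(a_i,a_k)$ is not $M$-generic. This point then lies on a geometrically irreducible curve $V(i,k)$ with partial degrees less than $M$, defined over an extension of $K$ of degree at most $2M$. Every $a_j$ with $j\le n$ has degree at least $d^{\theta n}$. So $V(i,k)$ is not a fiber of a projection, and it contains more than $2M^2$ conjugates of $(a_i,a_k)$. By B\'ezout's theorem these points determine its equation. They have bounded height $h_B$ by \eqref{eq:compare}, so Cramer's rule shows that $V(i,k)$ is $N$-bounded with $N=CM^3$.

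B\'ezout's theorem also gives a uniqueness statement. Suppose two irreducible curves pass through a point $(a_i,a_k)$ with $i,k\le n$, have partial degrees at most $Md^{\theta n/4}$, and are each defined over an extension of degree at most $2M$. Then they are equal, since they share at least $d^{\theta n}/4M^2>2M^2d^{\theta n/2}$ points.

Cover $[0,n]^2$ by boundedly many blocks of side at most $\theta n/4$, and consider one with upper corner $(i_0,k_0)$. For all special pairs in the block, the curves $(f^{i_0-i}\times f^{k_0-k})V(i,k)$ coincide. The ratio $\deg y/\deg x$ lies between $1/M$ and $M$ on $V(i,k)$, and passing to this image multiplies it by $d^{(k_0-i_0)-(k-i)}$. Hence $k-i$ takes only $O(\log M)$ values on the special pairs of the block.

Fix such a value with $d^{k-i}>N$, and let $(i,k)$ be the first special pair of the block on this diagonal. Every later one is of the form $(i+s,k+s)$, and uniqueness gives $V(i+s,k+s)=(f\times f)^sV(i,k)$. These curves are distinct. Otherwise one of them would be periodic, and would contain $(a_{i+j},a_{k+j})$ for infinitely many $j$. Then (i) would give $d^{k-i}\,\h_B(a)\le N\,\h_B(a)$, which is impossible as $\h_B(a)>0$. By Lemma \ref{lem:periodic}, the diagonal has $O(\log M)$ special pairs in the block. In total we have counted $O((\log M)^2)$ pairs.
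\end{proof}

\section{Transversality for Critical Orbits}\label{sec:squares}
This section constructs the squares used in the count. It concerns the family $f_t$ alone. We fix $\iota$ and a small $\eta>0$. Constants implicit in $O(\eta)$ depend only on $f$ and $K$, while other constants may depend on $\iota$ and $\eta$.

\subsection{The Critical Orbits}
Group together the wandering critical points whose forward orbits meet. For each group choose a common iterate $v=f^{i(c)}(c)$ with all $i(c)\ge1$. Let $\cV\subset\PP(K)$ be the set of these points, and let $s_0=\max i(c)$. The forward orbits of the $v\in\cV$ are disjoint and contain no critical point. Put
\[
\beta_v=d^{-s_0}\sum_{z\in f^{-s_0}(v)}(\deg_zf^{s_0}-1)=\sum_{f^{i(c)}(c)=v}(e_c-1)d^{-i(c)},
\]
where $\deg_z$ is the local degree. Then
\begin{equation}\label{eq:beta}
\sum_{v\in\cV}\beta_v\,\h_B(v)=H.
\end{equation}
The bifurcation measure $\nu_v=v^*T$ has no atoms, and its mass is $\h_B(v)$ by \eqref{eq:mass}.

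Fix $p_0$ with $d^{-p_0}\le\eta$. After removing finitely many points from $B^\circ$, choose compact sets $\Omega\subset\operatorname{int}\Omega'\subset\Omega'\subset B^\circ$ with $\nu_v(B^\circ\setminus\Omega)\le\eta$ for all $v$. We can arrange that, for some $r_0>0$, the discs $O_v(t)=\D(v(t),r_0)$ have the following two properties for all $t\in\Omega'$.
\begin{enumerate}[label=(O\arabic*),ref=(O\arabic*)]
\item\label{O1} If $0\le p\le p_0$, then $f_t^p(O_v(t))\cap O_{v'}(t)=\emptyset$ unless $p=0$ and $v=v'$.
\item\label{O2} No critical value of $f^{s_0}$ other than $v$ specializes at $t$ to a point of $O_v(t)$.
\end{enumerate}
By \ref{O2}, the preimages of $v(t)$ under $f_t^{s_0}$ locally form disjoint holomorphic graphs with constant multiplicities. Each component of $f_t^{-s_0}(O_v(t))$ contains exactly one of them. For $z$ in such a component, we write $e(z)$ for the degree of $f_t^{s_0}$ on the component.

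\subsection{Good Times}
\begin{definition}
Let $v\in\cV$, $t\in\Omega$ and $0<\rho\le1$. We say that $m$ is a \emph{$\rho$-good time} for $t$ if $\|v_m'(t)\|\ge d^{m/4}$ and $t$ has a neighborhood $U\subset\Omega'$, on which $t_1$ is injective, such that:
\begin{enumerate}
\item $v_m$ maps $U$ biholomorphically onto $\D(v_m(t),\rho)$;
\item there is a holomorphic map $\gamma:U\times\D(v_m(t),\rho)\to\PP$ with
\begin{equation}\label{eq:gamma}
f_\tau^m(\gamma(\tau,y))=y,\qquad\gamma(\tau,v_m(\tau))=v(\tau),\qquad\gamma(\tau,y)\in O_v(\tau).
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:vertical}
Let $Y\subset\PP$ be a connected open set. Let $U_m$ be a union of components of $v_m^{-1}(Y)$, of total degree $N_m$ over $Y$. Along any sequence of $m$, every weak limit of the measures $(\mathrm{id},v_m)_*(\nu_v|_{U_m})$ on $B^\circ\times Y$ has the form $\int\mu_t|_Y\,d\nu'(t)$, where $\nu'$ has mass at most $\limsup d^{-m}N_m$.
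\end{lemma}

\begin{proof}
These measures are $T\wedge S_m$, where $S_m$ is $d^{-m}$ times the graph of $v_m$ over $U_m$. The $S_m$ are closed positive currents on $B^\circ\times Y$ of bounded mass, and their projections to $B$ have area tending to zero. So any limit has the form $\int[\{t\}\times Y]\,d\nu'(t)$, with the stated bound on $\nu'$. As $T$ has continuous potentials, the products $T\wedge S_m$ converge along with $S_m$.
\end{proof}

\begin{proposition}\label{prop:good}
Let $v\in\cV$ and $\eta'>0$. If $\rho$ is small enough, then every sufficiently large $m$ is a $\rho$-good time for all $t\in\Omega$ outside a set of $\nu_v$-measure at most $\eta'$.
\end{proposition}

\begin{proof}
Cover $\PP$ by small discs $\D(y_i,r)$ such that the discs $\D(y_i,8r)$ have overlap bounded independently of $r$. Call a component $U\subset B$ of $v_m^{-1}(\D(y_i,8r))$ bad if one of the following holds:
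\begin{enumerate}
\item $U$ contains a point of $B\setminus B^\circ$, a critical point of $v_m$, or a point $t$ such that $f_t^m$ is ramified at $v(t)$;
\item $\int_Ut_1^*\omega>d^{-2m/3}$;
\item $\int_Uc_j^*\omega>d^{-(m-j)/2}$ for some critical point $c$ and some $1\le j\le m$, where $c_j=f^j(c)$.
\end{enumerate}
The maps $v_j$ and $c_j$ have degree $O(d^j)$, and no $v_j$ is a critical point. So there are $O(d^m)$ points as in (i). There are $O(d^m)$ components as in (ii) or (iii), because $\sum_{j\le m}d^jd^{(m-j)/2}=O(d^m)$. A connected cover of a disc has degree at most one more than its total ramification. Hence the bad components, for all $i$ together, have total degree at most $Cd^m$, with $C$ independent of $r$.

By Lemma \ref{lem:vertical}, the set of $t\in\Omega$ which lie in $U\cap v_m^{-1}(\D(y_i,r))$ for some $i$ and some bad $U$ has measure at most
\[
C\sup_{t\in\Omega,\ y\in\PP}\mu_t(\D(y,2r))+o(1).
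\]
Fix $r$ so that this is less than $\eta'/2$ for large $m$.

Now let $U$ be a component which is not bad. Identify $\D(y_i,8r)$ with $\{|y|<8r\}$, and use $u=v_m$ as a coordinate on $U$. By Dufresnoy's lemma, a holomorphic map from a disc to the sphere with small area $A$ has derivative $O(\sqrt A)$ on compact subsets. Applied to $t_1$, this shows that $\{|u|\le7r\}$ shrinks to a point and that $\|v_m'\|\ge d^{m/4}$ on its intersection with $\Omega$, for large $m$. Applied to the $c_j$, it shows that the sets $c_j(\{|u|\le7r\})$ with $j\le m-s_1$ have diameters summing to $O(d^{-s_1/4})$. Fix $s_1$ large in terms of $r$. There is then a thin round annulus $R\subset\{3r<|y|<5r\}$, centered at $0$, which misses all these sets.

The finite map $(u,z)\mapsto(u,f^{m-s_1}(z))$ is thus unramified over $\{|u|<7r\}\times R$. Over the diagonal $y=u$ it has the section $z=v_{s_1}$. A loop in the diagonal generates the fundamental group of $\{|u|<7r\}\times R$, so this section extends over that set. It also extends to a neighborhood of the whole diagonal, because (i) fails. In the coordinates $(u-y,y)$, these two sets contain a Hartogs figure. By Levi's extension theorem, the section extends to a meromorphic function $\gamma_1$ on
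\[
\{|u-y|<2r,\ |y|<3r\}.
\]
It satisfies $f^{m-s_1}(\gamma_1)=y$, so it has only finitely many limit values at each point. Hence it is a holomorphic map to $\PP$.

Each map $\gamma_1(u,\cdot)$ is an inverse branch of $f^{m-s_1}$, so its image has measure at most $1/2$ for the corresponding $\mu_\tau$. It therefore omits three points whose mutual distances are bounded below uniformly in $\tau\in\Omega'$. By Montel's theorem these maps are uniformly Lipschitz on $\{|y-u|<r/2\}$ for $|u|<2r$. Thus $\gamma_1(u,y)$ is within $O(|y-u|)$ of $v_{s_1}$.

Finally, discard a neighborhood of measure less than $\eta'/2$ of the finitely many $t$ for which $f_t^{s_1}$ is ramified at $v(t)$. Near the rest of $\Omega$, the local inverse of $f_\tau^{s_1}$ taking $v_{s_1}(\tau)$ to $v(\tau)$ is holomorphic in $\tau$, and maps a disc of uniform radius into $O_v(\tau)$. For small $\rho$, its composition with $\gamma_1$ is the required $\gamma$.
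\end{proof}

\subsection{A Common Scale}
A \emph{square} will mean an open subset of $\Omega'$ mapped isomorphically by $t_1$ onto a square in $\C$. We write $sQ$ for the concentric square scaled by $s$. Let $\chi_Q$ be the rescaled copy of one fixed smooth function with values in $[0,1]$, such that $\chi_Q=1$ on $(1-2\eta)Q$ and $\chi_Q=0$ outside $(1-\eta)Q$. Put $b(Q,v)=\int\chi_Q\,d\nu_v$.

\begin{proposition}\label{prop:squares}
There are $\rho\in(0,1]$ and $C_1>0$ with the following property. For every large $X$ there are a number $\delta\in[\ee^{-2X},\ee^{-X}]$, a family of disjoint squares of side $\delta$, and subfamilies $\cQ_v$ for $v\in\cV$, such that
\begin{equation}\label{eq:cover}
\sum_{Q\in\cQ_v}b(Q,v)\ge\h_B(v)-O(\eta).
\end{equation}
For each $Q\in\cQ_v$ there are an integer $m\in[X/C_1,C_1X]$ and a point $y_Q\in\PP$ such that:
\begin{enumerate}
\item $u=v_m$ maps $Q$ injectively into $\D(y_Q,\rho/2)$, and $\delta\|u'\|\ge1/C_1$ on $Q$;
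\item there is a holomorphic map $\gamma$ on $Q\times\D(y_Q,\rho)$ satisfying \eqref{eq:gamma};
\item $d^mb(Q,v)\ge1/C_1$, and $\int\chi_Q\circ u^{-1}\,d\mu_t=d^mb(Q,v)+o(1)$ as $X\to\infty$, uniformly in $Q$ and $t\in Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the chain rule there is an $A\ge2$ with $1+\|v_{m+1}'\|\le A(1+\|v_m'\|)$ on $\Omega$. Choose $\eta'$ small in terms of $\eta$ and $A$, and take $\rho$ from Proposition \ref{prop:good}. Then choose $\kappa>0$ small in terms of all these, and put $r=\eta\kappa/10$.

Say that $t\in\Omega$ \emph{fails at $m$} for $v$ if $m$ is not a $\rho$-good time for $t$, or if $\mu_t(\D(v_m(t),r))\le r^3$. The set $\{(t,y):\mu_t(\D(y,r))\le r^3\}$ is closed. Each of its fibers is covered by $O(r^{-2})$ discs of measure at most $r^3$. By Lemma \ref{lem:vertical} with $Y=\PP$, the points which fail at a given large $m$ have measure at most $\eta'+O(r)\le2\eta'$.

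Let $m(t,\delta)$ be the least $m$ with $\|v_m'(t)\|\ge\kappa/\delta$. If $X\le\log(1/\delta)\le2X$ and $m=m(t,\delta)$ is finite, then for large $X$,
\begin{equation}\label{eq:stop}
\kappa\le\delta\|v_m'(t)\|\le2A\kappa,\qquad m\ge\frac X{2\log A}.
\end{equation}
In particular, for fixed $t$ and $m$, the values of $\log(1/\delta)$ with $m(t,\delta)=m$ lie in an interval of length $\log2A$. Put $m_1=\lceil9X/\log d\rceil$. If $t$ does not fail at $m_1$, then $m(t,\delta)\le m_1$. Call $t$ \emph{usable} for $v$ if it fails neither at $m_1$ nor at $m(t,\delta)$. Averaged over $\log(1/\delta)\in[X,2X]$, the measure of the unusable points is at most
\[
2\eta'+\frac{m_1\log2A}X\cdot2\eta'\le\frac\eta{|\cV|}.
\]
So there is one $\delta$ for which this measure is at most $\eta$ for every $v$.

Pull back a grid of mesh $\delta$ by $t_1$, and keep the squares that meet $\Omega$. Averaging over translates of the grid, we may assume that the squares $(1-3\eta)Q$ cover $\Omega$ up to $\nu_v$-measure $O(\eta)$ for every $v$. Put $Q$ in $\cQ_v$ if $(1-3\eta)Q$ contains a point $t_Q$ that is usable for $v$. This gives \eqref{eq:cover}. Let $m=m(t_Q,\delta)$ and $y_Q=v_m(t_Q)$. Since $\kappa$ is small compared with $\rho/A$, Koebe's theorems and \eqref{eq:stop} give (i) and (ii). They also give $u((1-2\eta)Q)\supset\D(y_Q,r)$.

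We have $d^mb(Q,v)=\int\chi_Q\,v_m^*T$. Freezing the parameter at $t\in Q$ in the potential of $T$ turns this integral into $\int\chi_Q\circ u^{-1}\,d\mu_t$. The error is $o(1)$, because the potential is uniformly continuous and $dd^c\chi_Q$ has bounded mass. For $t=t_Q$ the new integral exceeds $r^3$, and (iii) follows.
\end{proof}

\section{A Lower Bound for Ramification}\label{sec:lower}
We now carry out the count described in the introduction.

\subsection{Marked Sheets}
Keep the notation of Proposition \ref{prop:squares}. For a small $\kappa_1>0$, let
\[
\cG_t=\{y\in\PP:\mu_t(\ovl\D(y,r))\ge\kappa_1r^3\text{ for all }0<r\le1\}.
\]
The covering argument used above, summed over dyadic radii, gives $\mu_t(\cG_t)\ge1-C\kappa_1$. If $y_j\in\cG_{t_j}$ and $(t_j,y_j)\to(t,y)$, then $y\in\supp\mu_t$.

For $Q\in\cQ_v$ and $t\in Q$, define a function $\Psi_v:\PP\to[0,1]$ by
\[
\Psi_v(\gamma(t,y))=\chi_Q(u^{-1}(y))\max\{0,\ 1-\dist(y,\cG_t)/\delta\}\qquad(y\in u(Q)),
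\]
and by zero elsewhere. Put $\Phi_v(z)=(1-1/e(z))\Psi_v(f_t^{s_0}(z))$, again extended by zero. Both functions have Lipschitz constant $\ee^{O(X)}$. If $Q\notin\cQ_v$, we set $\Psi_v=\Phi_v=0$. By Proposition \ref{prop:squares}(iii) and $f_t^*\mu_t=d\cdot\mu_t$, we can fix $\kappa_1$ so that for large $X$ and $Q\in\cQ_v$,
\begin{equation}\label{eq:means}
(1-\eta)b(Q,v)\le\int\Psi_v\,d\mu_t\le2b(Q,v),\qquad\int\Phi_v\,d\mu_t=\beta_v\int\Psi_v\,d\mu_t.
\end{equation}

\begin{lemma}\label{lem:local}
There is a $\sigma>0$ such that the following holds for large $X$. Let $Q\in\cQ_v$, let $W\to Q$ be a connected finite branched cover, and let $\alpha:W\to\PP$ be holomorphic. Suppose that $x\in W$ lies over $t\in\frac12Q$, that $\Phi_v(\alpha(x))>0$, and that $\deg W<e(\alpha(x))$. Then
\[
\int_W(f^{s_0+m}\alpha)^*T\ge\sigma.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples with $X\to\infty$ in which the integral tends to zero. Write $\varphi=f^{s_0+m}\alpha$. Rescale each $Q$ to the unit square $Q_0$, and rotate the sphere so that $y_Q=0$. We pass to a subsequence along which the squares shrink to a point $t_*\in\Omega'$, the rotations converge, and the maps $u$ converge locally uniformly to an injective map $u_*$. We may also assume that the rescaled points $t$ converge, and that $\varphi(x)\to y_*$. Then $y_*\in u_*((1-\eta)\ovl{Q_0})$. Moreover $y_*\in\supp\mu_*$, where $\mu_*$ is $\mu_{t_*}$ in the limiting coordinate.

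The potentials of the rescaled currents $T$ converge uniformly to the potential of the pullback $T_*$ of $\mu_*$ to $Q_0\times\PP$. The graphs of the $\varphi$ are effective analytic cycles in $Q_0\times\PP$ of degree less than $d^{s_0}$ over $Q_0$. Their intersections with $T$ have bounded mass, and $T-\omega$ has a bounded potential, so they have locally bounded area. By Bishop's theorem, a subsequence converges to an effective cycle $\Gamma$, both as currents and as sets. We have $T_*\wedge\Gamma=0$.

If $y$ is nonconstant on an irreducible component of $\Gamma$, then its image is an open set of $\mu_*$-measure zero, and so misses $y_*$. Hence the line $Q_0\times\{y_*\}$ is a component of $\Gamma$, and it is disjoint from all the others.

Let $Q'=(1-\eta/2)Q$, and let $W'$ be the component of $W|_{Q'}$ containing $x$. It follows that $\varphi\to y_*$ uniformly on $W'$. The function $u-y_*$ has exactly one zero in $Q'$ and is bounded away from zero on $\partial Q'$. By Rouch\'e's theorem, $u-\varphi$ eventually has exactly $\deg W'$ zeros on $W'$, counted with multiplicity.

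Now $f^{s_0}\alpha$ and $\gamma(\cdot,\varphi)$ are two lifts of $\varphi$ which agree at $x$, and $f^m$ is unramified along the second. So they agree on $W'$. By \eqref{eq:gamma}, the zeros of $u-\varphi$ are the points where $f^{s_0}\alpha$ meets $v$, with the same multiplicities. Since $f^{s_0}\alpha$ stays in $O_v$, the map $\alpha$ stays in one component of its preimage. All these multiplicities are therefore divisible by $e(\alpha(x))$. This is impossible, as $1\le\deg W'<e(\alpha(x))$.
\end{proof}

\subsection{The Count}
\begin{theorem}\label{thm:count}
Let $\theta>0$. For each $n$ in an infinite set of positive integers, let $a$ be a wandering point, depending on $n$, such that
\[
\h(a_n)\le d^{-\theta n}\quad\text{and}\quad[K(a_n):K]\ge d^{\theta n}.
\]
Then $\liminf\ram(a)/n\ge H$.
\end{theorem}

\begin{proof}
Put $M_1=d^{\lfloor n^{1/2}\rfloor}$ and $M_2=d^{\lfloor n^{1/3}\rfloor}$. For large $n$, every $a_k$ with $k\le n$ is $M_1$-generic. Call a pair $i<k$ \emph{distant} if $k-i>Cn^{1/3}$, with $C$ as in Proposition \ref{prop:generic}. By that proposition there is a set $I\subset[s_0,n]$ of $n-O(n^{2/3})$ integers such that $(a_i,a_k)$ is $M_2$-generic for all distant pairs in $I$. On the archimedean places of $K$, define
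\[
\Xi_n(w)=M_1^{1/2}\sum_{k\le n}\Lambda_w(a_k,M_1)+M_2^{1/2}\sum_{i,k\in I\text{ distant}}\Lambda_w((a_i,a_k),M_2).
\]
By Proposition \ref{prop:defect}, the integrals of the $\Xi_n$ are summable. By Fubini's theorem we can fix one embedding $\iota$ for which $\int_B\Xi_n\,t_1^*\omega\to0$.

Fix $\eta$, and apply Proposition \ref{prop:squares} with $X=(\log n)^2$. The number of squares, the numbers $\delta^{-1}$ and $d^m$, and the Lipschitz constants of $\Psi_v$ and $\Phi_v$ are all $\ee^{O(X)}$. We call an error \emph{negligible} if it is $O(\ee^{-cn^{1/3}})$ for some fixed $c>0$. Such errors contribute $o(1)$ even after summation over all squares and all pairs of indices.

In each square $Q$ choose a generic $t\in\frac12Q$ with $\Xi_n(t)\le C\delta^{-2}$, and form $\Psi_v$ and $\Phi_v$ at this $t$. Let $Z\to B$ be the cover of degree $D=[K(a):K]$ from Section \ref{sec:currents}. For $x\in Z_t$, let $\Delta(x)$ be the degree of the component of $Z|_Q$ containing $x$. A connected cover of $Q$ of degree $\Delta$ has total ramification at least $\Delta-1$. Writing $\langle\cdot\rangle_Q$ for the mean over $x\in Z_t$, we obtain
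\begin{equation}\label{eq:RH}
\ram(a)\ge\sum_Q\big\langle1-1/\Delta\big\rangle_Q.
\end{equation}

By Lemma \ref{lem:local}, applied to $\alpha=a_{k-s_0}$, we have $\Delta(x)\ge e(a_{k-s_0}(x))$ whenever $\Psi_v(a_k(x))>0$, unless $x$ lies in a component of degree less than $d^{s_0}$ on which $a_{k+m}^*T$ has mass at least $\sigma$. By \eqref{eq:mass} and \eqref{eq:compare}, the proportion of such $x$, for all $k$ and $v$ together, is at most $\ee^{O(X)}d^{-\theta n}$. This is negligible. For all other $x$ we claim that
\begin{equation}\label{eq:IE}
1-\frac1{\Delta(x)}\ge\sum_{k\in I}\sum_v\Phi_v(a_{k-s_0}(x))-\sum_{\substack{i,k\in I\\ i<k}}\sum_{v,v'}\Psi_v(a_i(x))\,\Psi_{v'}(a_k(x)).
\end{equation}
Indeed, by \ref{O1} at most one $\Psi_v(a_k(x))$ is nonzero for each $k$. The right side is affine in each of these nonzero values, so it suffices to check the inequality when they are replaced by $0$ or $1$. If $j\ge1$ of them equal $1$, the right side is at most $j(1-1/\Delta(x))-\binom j2\le1-1/\Delta(x)$.

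We average \eqref{eq:IE} over $x$ and sum over $Q$. By Proposition \ref{prop:one}, the mean $\langle\Phi_v(a_{k-s_0})\rangle_Q$ equals $\int\Phi_v\,d\mu_t$ up to a negligible error. By \eqref{eq:means}, \eqref{eq:cover} and \eqref{eq:beta}, the first sum in \eqref{eq:IE} contributes at least $|I|(H-O(\eta))$.

Next suppose that $p=k-i\le Cn^{1/3}$. The function $\Psi_v\cdot(\Psi_{v'}\circ f_t^p)$ has Lipschitz constant $\ee^{O(n^{1/3})}$, which is small compared with any positive power of $M_1$. So Proposition \ref{prop:one} again replaces its mean by its integral, up to a negligible error. This integral vanishes for $p\le p_0$ by \ref{O1}. In general, let $m$ be the integer attached to $Q$ and $v$. The map $f_t^m$ is injective on the support of $\Psi_v$, so $f_t^p$ is at most $d^{\max(p-m,0)}$ to one there. Hence
\[
\int\Psi_v\cdot(\Psi_{v'}\circ f_t^p)\,d\mu_t\le d^{-\min(p,m)}\int\Psi_{v'}\,d\mu_t.
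\]
We have $\sum_{p_0<p\le n}d^{-\min(p,m)}\le\eta+nd^{-X/C_1}\le2\eta$ and $\sum_Qb(Q,v')\le\h_B(v')$. By \eqref{eq:means}, these pairs contribute $O(\eta n)$.

Finally, let $i<k$ be distant, and let $m,m'$ be the integers attached to $v,v'$. Proposition \ref{prop:two} bounds $\langle\Psi_v(a_i)\Psi_{v'}(a_k)\rangle_Q$ by $Cd^{-m-m'}$ plus a negligible error. We have $d^{-m}\le d^{-X/C_1}$ and $d^{-m'}\le C_1b(Q,v')$. So the distant pairs contribute $O(n^2d^{-X/C_1})+o(1)=o(1)$.

Inserting these estimates in \eqref{eq:RH} gives $\liminf\ram(a)/n\ge H-O(\eta)$. Let $\eta\to0$.
\end{proof}

\section{From Ramification to Heights}\label{sec:final}
It remains to verify the hypothesis of Theorem \ref{thm:count} on the degree of $a_n$, which could be much smaller than that of $a$. We first do this for a minimal counterexample.

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:Lehmer}]
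Suppose that it fails for some $\eps\in(0,1)$. For each small $c>0$, choose a wandering point $a$ whose degree $D$ over $K$ is minimal subject to
\[
D^{1+\eps}\,\h(a)\le c.
\]
By the Northcott property, $D\to\infty$ as $c\to0$. Put $n=\lfloor(1+\eps/2)\log_dD\rfloor$, so that $\h(a_n)\le cD^{-\eps/2}$. If $a_n$ had degree at most $D^{\eps/4}$, it would satisfy the displayed inequality with a smaller degree. Hence $[K(a_n):K]>D^{\eps/4}$, and Theorem \ref{thm:count} applies with $\theta=\eps/8$. Along a sequence of values $c\to0$, it gives
\[
\ram(a)\ge(H-o(1))(1+\eps/2)\log_dD.
\]
The geometric degree of $a$ is at most $D$, and $D\,\h_B(a)$ is bounded by \eqref{eq:compare}. So Theorem \ref{thm:upper} gives $\ram(a)\le(H+o(1))\log_dD$. Since $H>0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $N=\log_d(1/\h(a))$. As $\ram(a)\ge0$, it suffices to consider sequences with $N\to\infty$. Fix $\eps'\in(0,1)$ and let $n=\lfloor(1-\eps')N\rfloor$. Then $\h(a_n)\le d^{-\eps'N}$. The assertion just proved, with $\eps=1$, gives $[K(a_n):K]\ge d^{\eps'n/3}$ for large $N$. By Theorem \ref{thm:count}, $\liminf\ram(a)/N\ge(1-\eps')H$. Let $\eps'\to0$.
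\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{thm:Lehmer}]
Let $D$ be the geometric degree of $a$, which is at most $[\ovl\Q K(a):\ovl\Q K]$. We may assume $D\,\h(a)\le1$. For $0<\eps'<H$, Theorems \ref{thm:lower} and \ref{thm:upper} and \eqref{eq:compare} give
\[
(H-\eps')\log_d\frac1{\h(a)}\le(H+\eps')\log_dD+C.
\]
Taking $\eps'$ small enough yields $\h(a)\ge cD^{-1-\eps}$.
\end{proof}

\begin{thebibliography}{AGMV19}

\bibitem[AGMV19]{AGMV19} M. Astorg, T. Gauthier, N. Mihalache and G. Vigny, \emph{Collet, Eckmann and the bifurcation measure}, Invent. Math. 217 (2019).

\bibitem[Bak06]{Bak06} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. 13 (2006).

\bibitem[Bak09]{Bak09} M. Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields}, J. Reine Angew. Math. 626 (2009).

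\bibitem[BR10]{BR10} M. Baker and R. Rumely, \emph{Potential Theory and Dynamics on the Berkovich Projective Line}, Math. Surveys Monogr. 159, AMS, 2010.

\bibitem[BLS93]{BLS93} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).

\bibitem[BD01]{BD01} J.-Y. Briend and J. Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\mathbb P^k(\C)$}, Publ. Math. IH\'ES 93 (2001).

\bibitem[Dob79]{Dob79} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem[Duj13]{Duj13} R. Dujardin, \emph{The supports of higher bifurcation currents}, Ann. Fac. Sci. Toulouse Math. 22 (2013).

\bibitem[FRL06]{FRL06} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).

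\bibitem[GV19]{GV19} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem[HS24]{HS24} P. Habegger and H. Schmidt, \emph{Lower bounds for the canonical height of a unicritical polynomial and capacity}, Forum Math. Sigma 12 (2024), e45.

\bibitem[HS26]{HS26} P. Habegger and H. Schmidt, \emph{Dynamical canonical heights and finite trees}, arXiv:2608.00774.

\bibitem[Haj24]{Haj24} M. Hajli, \emph{Toward a generalization of Lehmer's problem to adelic curves}, arXiv:2405.15572.

\bibitem[JX23]{JX23} Z. Ji and J. Xie, \emph{DAO for curves}, arXiv:2302.02583.

\bibitem[JX26]{JX26} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[Lau83]{Lau83} M. Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de Th\'eorie des Nombres, Paris 1981--82, Progr. Math. 38, Birkh\"auser, 1983.

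\bibitem[Leh33]{Leh33} D. H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. 34 (1933).

\bibitem[Loo24]{Loo24} N. Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem[LY26]{LY26} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Mah64]{Mah64} K. Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. 11 (1964).

\bibitem[McM87]{McM87} C. McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[Mel26]{Mel26} J. Mello, \emph{Dobrowolski-type lower bounds for canonical heights of polynomials of Frobenius type}, arXiv:2611.32713.

\bibitem[Mor00]{Mor00} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. 140 (2000).

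\bibitem[Pak23]{Pak23} F. Pakovich, \emph{Invariant curves for endomorphisms of $\PP\times\PP$}, Math. Ann. 385 (2023).

\bibitem[Sil07]{Sil07} J. H. Silverman, \emph{The Arithmetic of Dynamical Systems}, Grad. Texts in Math. 241, Springer, 2007.

\end{thebibliography}
\end{document}
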